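# A singly exponential bound in the Mordell–Lang theorem for tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** The intersection of a subvariety of the $n$-dimensional torus, defined by equations of degree at most $\delta$, with a group of rank $r$ is considered, in characteristic zero. It is shown to be covered by at most $(2n\delta)^{Cn^3(n+r)}$ translates of subtori contained in the variety, where $C$ is an absolute constant. In the bound of Rémond, the exponent of $\delta$ is itself exponential in $n$. Over the algebraic numbers the result extends to points close to the group in height. Two parts of the argument may be useful elsewhere: a Vojta inequality in which the admissible angle is only singly exponentially small, and a generic covering theorem that avoids any growth of degrees in the induction on dimension.

## 1. Introduction

Many exponential Diophantine problems ask for the points of an algebraic variety whose coordinates lie in a given multiplicative group. Their structure is described by the theorem of Laurent [10]. If $V$ is a subvariety of $\mathbb G_m^n$ in characteristic zero and $\Gamma$ is a subgroup of finite rank $r$, then
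$$V\cap\Gamma=\bigcup_{i=1}^{N}x_i(H_i\cap\Gamma),\tag{1.1}$$
where $x_i\in\Gamma$, the $H_i$ are subtori, and $x_iH_i\subset V$. It is known that $N$ can be bounded in terms of $n$, $r$ and the degree $\delta$ of the equations of $V$ alone (see Evertse [5]). Such uniformity has since been established for abelian varieties by Gao, Ge and Kühne [8], and for semiabelian varieties by Han, Luo and Yu [9].

Satisfactory bounds are available in two special cases. For hyperplanes, Amoroso and Viada [1], sharpening Evertse, Schlickewei and Schmidt [6], bounded the number of non-degenerate solutions by $(8n)^{4n^4(n+r+1)}$. For $r=0$, the bounds in [1] and in Martínez [11] are polynomial in $\delta$ and singly exponential in $n$.

In general, however, both existing methods lose a second exponential. One of them treats every monomial as a new unknown and appeals to the linear case. The logarithm of the resulting bound is then a power of the number of monomials, which can be $\binom{n+\delta}{n}$. The other, due to Rémond [15], applies the method of Vojta and Faltings directly to $V$, and gives a bound of the shape
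$$N\le(2\delta)^{(r+1)n^{O(n^2)}}.\tag{1.2}$$
This leaves the question of whether the exponent in (1.2) can be made polynomial in $n$.

We show that it can. Vojta's method excludes points of rapidly increasing heights that lie in a narrow cone of $\Gamma\otimes\mathbb R$. In [15], both the required ratio of heights and the inverse width of the cone are doubly exponential. The ratio enters the count only through its logarithm, but the width enters directly. We widen the cone by proving a lower bound for an intersection number that is proportional to the degrees of the subvarieties met in the proof. These very large degrees then cancel in the generalized Vojta inequality of Rémond [16], in the form proved by Dill [4].

A gap principle of the kind introduced by Mumford [12] is also needed, and the height of $V$ has to be eliminated (cf. [14, 15]). For both purposes we use only linear algebra among the equations of degree $\delta$ that vanish on the points being counted. The idea of recovering coefficients from solutions by determinants is familiar from Bombieri and Zannier [3] and from [6]. Points of small height are handled by the theorem of [1].

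Section 2 gives the assumptions and three theorems, Section 3 treats some special cases, and Section 4 comments on the scope of the results. Appendix A contains the generic covering theorem. The theorems are proved in Appendix B, from propositions in Appendix C and lemmas in Appendix D. The first three lemmas are the principal results quoted from the literature.

## 2. Counting cosets in subvarieties of tori

Let $K$ be an algebraically closed field of characteristic zero. Let $n\ge1$, $\delta\ge1$ and $r\ge0$ be integers, and put $\mathbb G=(K^*)^n$. A *coset* is a translate of a connected algebraic subgroup of $\mathbb G$, and may be a single point. For a closed set $X\subset\mathbb G$, denote by $X^\circ$ the set of its points that lie on no coset of positive dimension contained in $X$. Throughout, $C$ is a positive absolute constant, not always the same.

**Assumption 1.** $V$ is the set of common zeros in $\mathbb G$ of polynomials over $K$ of total degree at most $\delta$.

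**Assumption 2.** $\Gamma$ is a subgroup of $\mathbb G$ with $\dim_{\mathbb Q}(\Gamma\otimes\mathbb Q)\le r$.

We do not require $V$ to be irreducible or $\Gamma$ to be finitely generated.

**Theorem 1.** *Let Assumptions 1 and 2 hold. Then (1.1) holds with*
$$N\le(2n\delta)^{Cn^3(n+r)}.\tag{2.1}$$
*In particular, the same bound holds for the number of points of $V^\circ\cap\Gamma$.*

Theorem 1 is deduced by specialization from a stronger arithmetic statement, for which we introduce

**Assumption 3.** $K=\overline{\mathbb Q}$.

Let $h$ be the absolute logarithmic Weil height, with the maximum norm at the infinite places. For a polynomial $f$, let $h(f)$ be the projective height of its coefficients. Put $\|x\|=\sum_i h(x_i)$. This extends to a norm on the real vector space $\mathbb G\otimes\mathbb R$, in which the image of $x$ is written $[x]$. Define
$$\Gamma_\varepsilon=\{\gamma z:\gamma\in\Gamma,\ z\in\mathbb G,\ \|z\|\le\varepsilon\}.$$

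**Theorem 2.** *Let Assumptions 1–3 hold, and let $\varepsilon=(2n\delta)^{-Cn^3}$. Then $V\cap\Gamma_\varepsilon$ is covered by at most $(2n\delta)^{Cn^3(n+r)}$ cosets contained in $V$.*

Statements of this kind originate with Poonen [13], and were made uniform in [15]. The Diophantine approximation needed for Theorem 2 is contained in the next result. Put
$$G=(2n\delta)^{C_0n^2},$$
where $C_0$ is a sufficiently large absolute constant, fixed from now on.

**Theorem 3.** *Let Assumption 3 hold, with $n\ge2$. Let $X\subset\mathbb G$ be the zero set of an irreducible polynomial $f$ of degree at most $\delta$. Then there are no points $x_1,\dots,x_n\in X^\circ$ such that $\|x_1\|\ge2^G(1+h(f))$ and, for $j=2,\dots,n$,*
$$\|x_j\|\ge2^G\|x_{j-1}\|,\qquad\left\|\frac{[x_j]}{\|x_j\|}-\frac{[x_1]}{\|x_1\|}\right\|\le\frac1G.\tag{2.2}$$

The new feature, relative to [15], is that the last condition involves $G$ rather than $2^G$.

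## 3. Special cases

Consider first a purely exponential system. Given $g_0,\dots,g_r\in\mathbb G$, we seek the $k\in\mathbb Z^r$ such that $g_0g_1^{k_1}\cdots g_r^{k_r}\in V$. Theorem 1, applied to $g_0^{-1}V$, shows that they form a union of at most $(2n\delta)^{Cn^3(n+r)}$ translates of subgroups of $\mathbb Z^r$.

Next let $V$ be the hyperplane $c_1x_1+\dots+c_nx_n=1$. A solution with no vanishing subsum lies in $V^\circ$. So $\Gamma$ contains at most $(2n)^{Cn^3(n+r)}$ such solutions, and the exponent is of smaller order, by a factor $n$, than in the bound quoted from [1].

For an example in which both earlier methods give doubly exponential bounds, let $V$ be defined by the vanishing of the $k\times k$ determinant $\det(c_{ij}x_{ij})$. Here $n=k^2$, $\delta=k$, and there are $k!$ monomials. Theorem 1 gives $\log N=O(k^6(k^2+r)\log 2k)$.

Finally, the equations $x_1^\delta=\dots=x_n^\delta=1$ have $\delta^n$ isolated solutions in a group of rank zero. Thus the exponent of $\delta$ must grow at least linearly in $n$, and the remaining exponential in (2.1) cannot be removed.

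## 4. Final comments

1. We do not claim that the polynomial $n^3(n+r)$ is optimal. For $r=0$, Martínez [11] obtained the sharp exponent $n$ of $\delta$.

2. The term $n^4$ comes only from the count of small points. That count is used once along each branch of the induction, while the other steps contribute $n^3(r+1)$.

3. The constant $C$ is effectively computable. As usual with Vojta's method, the proof gives no bound for the heights of the $x_i$ in (1.1).

4. The dependence on the rank is exponential, as in (1.2). The base is now $(2n\delta)^{Cn^3}$.

## Appendix A: Generic covering theorem

For $Z\subset\mathbb G$, let $I(Z)$ be the vector space of polynomials of degree at most $\delta$ that vanish on $Z$. A non-empty subset $E\subset Z$ is called

- *full* in $Z$ if $I(E)=I(Z)$;
- *thin* in $Z$ if it is not full;
- *flat* in $Z$ if it lies in a coset on which every element of $I(Z)$ vanishes.

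The degree of a subvariety of $(K^*)^k$ means the degree of its closure in $\mathbb P^k$.

**Theorem A.** *Let $\mathcal F$ be a family of finite subsets of $\mathbb G$, and let $B,B'\ge1$. Assume:*

*(i) every subset of a member of $\mathcal F$ is in $\mathcal F$;*

*(ii) every non-empty $Z\in\mathcal F$ is a union of at most $B$ sets thin in $Z$ and at most $B'$ sets flat in $Z$.*

*Then every $Z\in\mathcal F$ is a union of at most $B'(2\delta B)^n$ sets flat in $Z$.*

*Proof.* We show by induction on $e$ that $B'(2\delta B)^e\deg Y$ flat sets suffice whenever $Z$ lies in an irreducible variety $Y\subset\mathbb G$ of dimension $e$. For $e=0$ this holds because a point is a coset.

Let $e\ge1$, and let $E$ be one of the thin sets in (ii). A polynomial in $I(E)\setminus I(Z)$ does not vanish identically on $Y$. By Bézout's theorem it cuts $Y$ in irreducible components $Y'$ of dimension $e-1$, whose degrees sum to at most $\delta\deg Y$. Apply the induction hypothesis to each $E\cap Y'$. A set flat in $E\cap Y'$ is flat in $Z$, because $I(Z)\subset I(E\cap Y')$. The total number of flat sets is therefore at most
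$$B'+B\,(\delta\deg Y)\,B'(2\delta B)^{e-1}\le B'(2\delta B)^e\deg Y.$$
Now take $Y=\mathbb G$. ∎

The variety $Y$ serves only for counting. Condition (ii) does not refer to it, so its degree never enters a Diophantine estimate.

## Appendix B: Definitions and proofs of theorems

Theorems 1 and 2 are trivial for $n=1$, so suppose $n\ge2$. Except in the proof of Theorem 1 and in Lemma 7, Assumption 3 is in force from now on. Define
$$D=(2n\delta)^n,\qquad\Theta=\delta\{200n^5\log(n^2\delta)\}^{n^3},\qquad\varepsilon_0=(4\delta D\Theta)^{-1}.$$
There are at most $D$ monomials of degree at most $\delta$, and $\Theta\le(2n\delta)^{Cn^3}$.

For a finite set $\mathcal W\subset\mathbb Z^n$, put $|x|_{\mathcal W}=\max_{w\in\mathcal W}h(x^w)$. This extends to a seminorm on $\mathbb G\otimes\mathbb R$. When $\mathcal W$ consists of the differences of the exponents occurring in a polynomial $f$, we write $|x|_f$.

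Let $f^x$ be the polynomial $z\mapsto f(xz)$. A *face sum* of $f$ is the sum of the terms whose exponents lie on a given non-empty proper face of its Newton polytope. A zero of $f$ in $\mathbb G$ is *regular* if no face sum vanishes at it. A *circuit* of $I(Z)$ is a non-zero element whose set of monomials is minimal under inclusion.

The theorems are proved in reverse order, since each is needed for the preceding one.

*Proof of Theorem 3.* Suppose that $x=(x_1,\dots,x_n)$ is such a tuple. For large $Q$ put $a_j=\lfloor Q/\|x_j\|\rfloor$. We apply Lemma 1 to the closure $\bar X\subset\mathbb P^n$, with $m=n$, $U=X^n$ and $u=n(n-1)$.

Consider on $\mathbb G^n$ the $u$ characters
$$\chi^a_{j\nu}(y)=y_{j\nu}^{a_j}\,y_{1\nu}^{-a_1},\qquad2\le j\le n,\quad1\le\nu\le n.\tag{B.1}$$
Let $\mathcal X\subset\bar X^n\times(\mathbb P^1)^u$ be the closure of their graph over $U$. Let $\mathcal M$ be the pull-back of $\mathcal O(1,\dots,1)$ from $(\mathbb P^1)^u$, and put $\mathcal P=\mathcal N\otimes\mathcal M$. Then $\mathcal M$ is nef and $\mathcal P$ is very ample. Take for $\Xi$ the Segre–Veronese coordinates of $\mathcal P$.

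Each character (B.1) is a quotient of two monomials of multidegree $a$. Indeed, one multiplies both $(W^{(j)}_\nu)^{a_j}(W^{(1)}_0)^{a_1}$ and $(W^{(j)}_0)^{a_j}(W^{(1)}_\nu)^{a_1}$ by $\prod_{l\ne1,j}(W_0^{(l)})^{a_l}$. Sending the two coordinates of each $\mathbb P^1$ to these two monomials defines an injection $\mathcal M\to\mathcal N^{\otimes u}$, which is an isomorphism over $U$. Hence condition (a) of Lemma 1 holds with $\tau=u+1$.

Condition (b) holds because $\mathcal P\otimes\mathcal M^{-1}=\mathcal N$ is generated by the $\mu=(n+1)^n$ monomials $\prod_j(W^{(j)}_{\nu_j})^{a_j}$. With these choices, (2.2) gives, as $Q\to\infty$,
$$h(\Xi(x))-h(\Omega(x))=\sum_{j=2}^n\|x_j^{a_j}x_1^{-a_1}\|\le\frac{nQ}{G}+O(1).\tag{B.2}$$

By Proposition 2, condition (c) holds with $\theta=2^u(2\delta)^n$.

It follows that $\Lambda\le(2n\delta)^{Cn^2}$ and $\psi\le(2n^2)^{n^2}$. We also have the standard estimates $h(\bar X)\le h(f)+Cn^2\delta$ and $h(W^{(j)}(x))\ge\|x_j\|/n$. Thus the assumed lower bounds for the $\|x_j\|$ imply condition (d), if $C_0$ and $Q$ are large enough.

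Lemma 1 and (B.2) now give
$$Q-O(1)\le\sum_ja_jh(W^{(j)}(x))\le8u\theta(\tau n)^u\,\frac{nQ}{G}+O(1).$$
But $8nu\theta(\tau n)^u\le(2n\delta)^{Cn^2}<G$ when $C_0$ is large. Letting $Q\to\infty$ gives a contradiction. ∎

*Proof of Theorem 2.* We may suppose $\varepsilon\le\varepsilon_0$. Let $S$ be the real span of $[\Gamma]$, so that $\dim S\le r$. By Proposition 4, the finite subsets of $\Gamma_\varepsilon$ satisfy the conditions of Theorem A with
$$B=D^{Cn(r+1)},\qquad B'=(2n\delta)^{Cn^3(n+r)}.$$
Thus $B'(2\delta B)^n$ is bounded as in (2.1). If $Z\subset V$, then $I(Z)$ contains the equations of $V$, so a set flat in $Z$ lies in a coset contained in $V$. This proves the assertion for every finite subset of $V\cap\Gamma_\varepsilon$, and Lemma 7(i) completes the proof. ∎

*Proof of Theorem 1.* Let $Z\subset V\cap\Gamma$ be finite, and take $\phi$ as in Lemma 7(ii). The group generated by $\phi(Z)$ is a quotient of a subgroup of $\Gamma$, so it has rank at most $r$. Apply Theorem 2 to this group and $V^\phi$. By Lemma 7(ii), $Z$ is then covered by at most $(2n\delta)^{Cn^3(n+r)}$ cosets contained in $V$. By Lemma 7(i), so is $V\cap\Gamma$. Discard the cosets that miss $\Gamma$, and choose a point $x_i\in\Gamma$ in each of the others. ∎

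## Appendix C: Propositions

In the first two propositions, $X\subset\mathbb G$ is defined by equations of degree at most $\delta$, and $Y_1,\dots,Y_n\subset X$ are irreducible closed subvarieties, each meeting $X^\circ$. Put $Y=\prod_jY_j$, $e_j=\dim Y_j$ and $e=\sum_je_j$.

The generic finiteness of the following difference map is classical (cf. Faltings [7]). What we need is the comparison of degrees.

**Proposition 1.** *Let $\Phi(y)=(y_2/y_1,\dots,y_n/y_1)$, and let $\Sigma$ be the closure of $\Phi(Y)$ in $\mathbb G^{n-1}$. Then $\dim\Sigma=e$ and*
$$\prod_{j=1}^n\deg Y_j\le2^e(2\delta)^n\deg\Sigma.$$

*Proof.* Let $\hat Y_j$ be the set of common zeros of $I(Y_j)$ in $\mathbb G$. Then $Y_j\subset\hat Y_j\subset X$. The stabilizer of $\hat Y_j$ is finite, since otherwise every point of $Y_j$ would lie on a coset of positive dimension in $X$.

Suppose that $wY_j\subset\hat Y_j$. Then $f\mapsto f^w$ maps the finite-dimensional space $I(Y_j)$ injectively into itself, and hence onto itself. Therefore
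$$wY_j\subset\hat Y_j\quad\text{implies}\quad w\hat Y_j=\hat Y_j.\tag{C.1}$$

We choose $y_j\in Y_j$ successively so that $T_k=\bigcap_{j\le k}y_j^{-1}\hat Y_j$ has dimension at most $n-k$, starting from $T_0=\mathbb G$. Given $T_{k-1}$, pick in each of its components of positive dimension a point $w$ outside the stabilizer of $\hat Y_k$. By (C.1), the $y\in Y_k$ with $wy\notin\hat Y_k$ form a non-empty open subset of $Y_k$. Take $y_k$ in the intersection of these finitely many open sets. Then none of those components lies in $y_k^{-1}\hat Y_k$, as required.

Thus $T_n$ is finite. Equivalently, the restriction of $\Phi$ to $\hat Y=\prod_j\hat Y_j$ has a finite fibre through the chosen point of $Y$.

The map $\Psi(y)=(y_1,\Phi(y))$ is an automorphism of $\mathbb G^n$, and its inverse is given by monomials of degree at most 2. Hence $\Psi(\hat Y)$ is defined by equations of degree at most $2\delta$. Let $Y'$ be an irreducible component of $\Psi(\hat Y)\cap(\mathbb G\times\Sigma)$ that contains $\Psi(Y)$. Its projection to $\Sigma$ has a finite non-empty fibre, so
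$$e\le\dim Y'\le\dim\Sigma\le e.$$
Therefore $\dim\Sigma=e$, and $\Psi(Y)=Y'$ has codimension $n$ in $\mathbb G\times\Sigma$.

Starting from $\mathbb G\times\Sigma$, cut $n$ times by an equation of $\Psi(\hat Y)$ that does not vanish on the current variety, keeping each time a component that contains $Y'$. This ends at $Y'$, so Bézout's theorem gives $\deg Y'\le(2\delta)^n\deg\Sigma$.

Finally, take $e_j$ general affine linear equations on the $j$th factor, for each $j$. They cut $Y$ in $\prod_j\deg Y_j$ points. After the change of variables $\Psi$ they have degree at most 2, so $\prod_j\deg Y_j\le2^e\deg Y'$. ∎

The homogeneity used next is also a feature of the arguments of Vojta [18] and Rémond [15].

**Proposition 2.** *Let $a_1,\dots,a_n$ be positive integers. Let $\mathcal Y\subset(\mathbb P^n)^n\times(\mathbb P^1)^{n(n-1)}$ be the closure of the graph of the characters (B.1) over $Y$, and let $\mathcal M$ be the pull-back of $\mathcal O(1,\dots,1)$ from the second factor. Then*
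$$(\mathcal M^e\cdot\mathcal Y)\ge2^{-e}(2\delta)^{-n}\prod_{j=1}^na_j^{e_j}\deg Y_j.$$

*Proof.* The case $e=0$ is trivial. For a set $J$ of $e$ pairs $(j,\nu)$, let $d_J(a)$ be the degree of the map $Y\to\mathbb G_m^e$ given by the corresponding characters, taken to be zero if the map is not dominant. The class of a point on $\mathbb P^1$ has square zero, so
$$(\mathcal M^e\cdot\mathcal Y)=e!\sum_Jd_J(a).$$

The tropical variety of $Y$ is the product of those of the $Y_j$, with multiplicities multiplied. Its maximal cones may therefore be taken of the form $\sigma=\sigma_1\times\dots\times\sigma_n$. Passing from $\mathbf 1=(1,\dots,1)$ to $a$ composes the matrix of the map with multiplication by $a_j$ on the $j$th block. This scaling maps each $\sigma$ onto itself, and has determinant $\prod_ja_j^{e_j}$ on its span. By Lemma 3,
$$d_J(a)=d_J(\mathbf 1)\prod_ja_j^{e_j}.$$

For $a=\mathbf 1$ the characters are the coordinates of $\Phi$. Since $\dim\Sigma=e$, the number $e!\sum_Jd_J(\mathbf 1)$ is at least the degree of the closure of $\Sigma$ in $(\mathbb P^1)^{n(n-1)}$ with respect to $\mathcal O(1,\dots,1)$. That degree is at least $\deg\Sigma$, because affine linear forms define sections of this bundle. Now apply Proposition 1. ∎

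**Proposition 3.** *Let $f$ have degree at most $\delta$ and at least two terms. Let $S\subset\mathbb G\otimes\mathbb R$ be a subspace of dimension at most $r$. Consider the regular zeros $x$ of $f$ such that $|x|_f\ge1+h(f)$ and $[x]$ is within distance 1 of $S$ for $|\cdot|_f$. Their values $|x|_f$ lie in at most $D^{Cn(r+1)}$ of the intervals $[2^k,2^{k+1})$, $k\in\mathbb Z$.*

*Proof.* Apply Lemma 4 to the differences of the exponents of $f$, obtaining $s$, $H$, $J$, $\pi$ and points $x'$. Let $f'$ be the restriction of $f$ to $\mathbb G^J$. Projection onto $\mathbb R^J$ maps the Newton polytope of $f$ bijectively onto that of $f'$, which has full dimension $s$. In particular $h(f')=h(f)$.

Translation by an element of $H$ multiplies all monomials of $f$ by the same scalar. Hence $x'$ is a regular zero of $f'$, and $|x'|_f=|x|_f$. If $s=1$, there are at most $\delta$ possibilities for $x'$ and we are done. Suppose $s\ge2$.

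If $x'$ lay on a coset of positive dimension in $\{f'=0\}$, then $f'(x'\lambda^w)$ would vanish identically in $\lambda$, for some non-zero $w\in\mathbb Z^J$. The terms carrying the highest power of $\lambda$ form a face sum, and this contradicts regularity. So $x'\in X^\circ$, where $X$ is the zero set of one of the at most $\delta$ irreducible factors $g$ of $f'$. By Gelfond's inequality ([2], Theorem 1.6.13), $h(g)\le h(f)+n\delta$.

The points with $\|x'\|<2^{2G}(1+h(f))$ satisfy
$$1+h(f)\le|x|_f\le\delta\,2^{2G}(1+h(f)),$$
so they account for at most $3G$ intervals.

For each remaining point, $[x']$ is within distance $D$ of $\pi S$, by Lemma 4. The unit vector $[x']/\|x'\|$ is therefore within $1/(4G)$ of the ball of radius 2 about zero in $\pi S$. By Lemma 6, this ball is covered by at most $(17G)^r$ balls of radius $1/(4G)$. So these points fall into at most $\delta(17G)^r$ classes, in each of which $g$ is fixed and the unit vectors differ by at most $1/G$.

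Theorem 3 applies in dimension $s\le n$, and remains true when $G$ is increased. Choosing points greedily in order of height, we see that in each class the values $\|x'\|$ lie in at most $s-1$ intervals of the form $[A,2^GA)$. As $1/D\le|x|_f/\|x'\|\le\delta$, each of these accounts for at most $3G$ dyadic intervals. The total is at most
$$3G\{1+n\delta(17G)^r\}\le D^{Cn(r+1)}.\qquad∎$$

**Proposition 4.** *Let $S\subset\mathbb G\otimes\mathbb R$ be a subspace of dimension at most $r$. Let $Z\subset\mathbb G$ be finite and non-empty, with $[x]$ within distance $\varepsilon_0$ of $S$, for $\|\cdot\|$, for every $x\in Z$. Then $Z$ is a union of at most $D^{Cn(r+1)}$ thin sets and at most $(2n\delta)^{Cn^3(n+r)}$ flat sets.*

*Proof.* If $I(Z)=0$, then $Z$ is flat. Otherwise Lemma 5 gives a basis $f_1,\dots,f_p$ of $I(Z)$ consisting of circuits, with $p\le D$. Each $f_i$ has at least two terms, because $Z$ is non-empty.

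Measure distances and diameters by the seminorm $|\cdot|=\max_i|\cdot|_{f_i}$. Since $|\cdot|\le\delta\|\cdot\|$, every point of $Z$ is within $1/(4D\Theta)$ of $S$. So Lemma 6 applies to subsets of $Z$ whenever $\rho\ge1/(D\Theta)$.

Let $E_0$ be a full subset of least diameter. Fix $x_0\in E_0$ and put $L=\max(1,\operatorname{diam}E_0)$. By Lemma 5,
$$h(f_i^{x_0})\le2D^2L\tag{C.2}$$
for all $i$. By the same lemma, every full set $E$ satisfies
$$|x/x_0|\le D^2(3L+\operatorname{diam}E),\qquad x\in E.\tag{C.3}$$
We divide $Z$ into three parts.

*Irregular points.* A proper face of a Newton polytope is determined by at most $n$ of the exponents on it. So the $f_i$ have at most $D^{n+1}$ face sums altogether. None of these belongs to $I(Z)$, because the $f_i$ are circuits. The points of $Z$ at which a given face sum vanishes therefore form a thin set. Remove all such points.

*Distant points.* Consider the remaining $x$ with $|x/x_0|\ge12D^2L$. For each, choose $i$ with $|x/x_0|=|x/x_0|_{f_i}$. Then $x/x_0$ is a regular zero of $f_i^{x_0}$ and lies within distance 1 of $S$. By (C.2), $|x/x_0|_{f_i}\ge1+h(f_i^{x_0})$. Proposition 3 shows that these points occupy at most $D^{Cn(r+1)}$ of the shells
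$$2^k\le|x/x_0|<2^{k+1}.$$
For each occupied shell, $2^k>6D^2L$. By Lemma 6, its points split into at most $(156D^2)^r$ sets of diameter at most $2^k/(3D^2)$. If one of these sets were full, (C.3) would give
$$2^k\le3D^2L+2^k/3<2^k.$$
So they are all thin.

*Central points.* The points with $|x/x_0|<12D^2L$ form a set of diameter at most $24D^2L$. If $L>1$, split it into at most $(624D^2)^r$ sets of diameter at most $L/2$. These are thin, by the choice of $E_0$.

If $L=1$, split it instead into at most $(312D^3\Theta)^r$ sets $E$ of diameter at most $1/(D\Theta)$. Apply Lemma 4 with $\mathcal W$ the union, over $i$, of the sets of differences of exponents of $f_i$. The common zero set $V_Z$ of $I(Z)$ is invariant under the resulting subtorus $H$.

Fix $y\in E$. For $x\in E$, the point $(x/y)'$ lies in $y^{-1}V_Z$, and
$$\|(x/y)'\|\le D|x/y|\le1/\Theta.$$
By Lemma 2, these points lie in at most $\Theta^n$ cosets $T\subset y^{-1}V_Z$. Hence $E$ is covered by the cosets $yTH\subset V_Z$, and is a union of at most $\Theta^n$ flat sets.

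In all we have used at most $D^{Cn(r+1)}$ thin sets and at most $(312D^3\Theta)^r\Theta^n$ flat sets. ∎

## Appendix D: Technical lemmas

For the first lemma, let $m\ge2$, and let $\bar X\subset\mathbb P^n$ be irreducible of positive dimension. Let $h(\bar X)$ be its projective height, as in [4], and put $u=m\dim\bar X$. Let $W^{(j)}$ be the homogeneous coordinates on the $j$th factor of $\bar X^m$.

Let $\mathcal X$ be an irreducible projective variety with a morphism to $\bar X^m$ that is an isomorphism over a non-empty open set $U$. For positive integers $a=(a_1,\dots,a_m)$, let $\mathcal N$ be the pull-back of $\mathcal O(a_1,\dots,a_m)$ to $\mathcal X$.

**Lemma 1** (Rémond [16], Dill [4])**.** *Let $\mathcal M$ be a nef line bundle and $\mathcal P$ a very ample line bundle on $\mathcal X$. Let $x\in U$, and let $\tau,\mu,\theta$ be positive integers. Assume:*

*(a) There is an injection $\mathcal P\to\mathcal N^{\otimes\tau}$, an isomorphism over $U$, under which a system $\Xi$ of homogeneous coordinates for $\mathcal P$ consists of monomials of multidegree $\tau a$.*

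*(b) There is an injection $\mathcal P\otimes\mathcal M^{-1}\to\mathcal N$, an isomorphism over $U$, and $\mathcal P\otimes\mathcal M^{-1}$ is generated by a family $\Omega$ of $\mu$ sections that are monomials of multidegree $a$.*

*(c) For every product $Y=\prod_jY_j\ni x$ of irreducible closed subvarieties of $\bar X$, the closure $\mathcal Y$ of $Y\cap U$ in $\mathcal X$ satisfies*
$$(\mathcal M^{\dim Y}\cdot\mathcal Y)\ge\theta^{-1}\prod_ja_j^{\dim Y_j}\deg Y_j.$$

*(d) With $\Lambda=\theta(2\tau u)^u(n+1)(\deg\bar X)^m$ and $\psi=\prod_{i=1}^u(2i+1)$,*
$$a_j\ge\Lambda^\psi a_{j+1}\quad(j<m),\qquad h(W^{(j)}(x))\ge\Lambda^{2\psi}\mu^u(h(\bar X)+1)\quad(j\le m).$$

*Then*
$$\sum_ja_jh(W^{(j)}(x))\le8u\theta(\tau m)^u\{h(\Xi(x))-h(\Omega(x))\}.\tag{D.1}$$

*Proof.* These are the hypotheses of Theorem 1.1 of [4], with $\omega=-1$, $t_1=\tau$ and $t_2=\delta_j=1$ in the notation there. That theorem is stated with the constant $\Lambda^\psi$. However, the inequality established at the end of its proof, in Section 5 of [4], has the constant $4\epsilon^{-1}$, which is replaced by $\Lambda^\psi$ only in the last sentence. The number $\epsilon$ is defined at the start of Section 3 of [4] by
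$$\epsilon^{-1}=2u'\theta(t_1m)^{u'}\prod_jd_j^{1+\omega},$$
where $u'\le u$ is the dimension of a certain subproduct and the $d_j$ are the degrees of its factors. For $\omega=-1$ the last product equals 1, which gives (D.1). ∎

**Lemma 2** (Amoroso and Viada [1], Theorem 1.2)**.** *Let $V\subsetneq\mathbb G$ be defined by equations of degree at most $\delta$. Then the points $x\in V$ with $\|x\|\le1/\Theta$ lie in at most $\Theta^n$ cosets contained in $V$.*

The theorem in [1] is slightly stronger. It has a smaller constant in place of $\Theta$, and uses the height $h(1:x_1:\dots:x_n)\le\|x\|$.

**Lemma 3** (Sturmfels and Tevelev [17], Theorem 1.1)**.** *Let $Y\subset\mathbb G_m^k$ be irreducible of dimension $e$. Give its tropical variety a fan structure, with multiplicities $m_\sigma$ on the maximal cones. Let $\chi:\mathbb G_m^k\to\mathbb G_m^e$ be a homomorphism with matrix $A$. Then the degree of $\chi|_Y$, taken to be zero if this map is not dominant, equals*
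$$\sum_\sigma m_\sigma|\det A_\sigma|.$$
*The sum is over the maximal cones whose image contains a fixed general point of $\mathbb R^e$, and $A_\sigma$ is the restriction of $A$ to the lattice of integer points in the span of $\sigma$.*

**Lemma 4.** *Let $\mathcal W\subset\mathbb Z^n\cap[-\delta,\delta]^n$ span a space of dimension $s\ge1$. Let $H$ be the identity component of $\{x:x^w=1\text{ for all }w\in\mathcal W\}$. Choose a set $J$ of $s$ indices such that projection onto $\mathbb R^J$ is injective on the span of $\mathcal W$, and put $\mathbb G^J=\{x:x_i=1\text{ for }i\notin J\}$.*

*Then for every $x\in\mathbb G$ there is a point $x'\in xH\cap\mathbb G^J$. Moreover $[x']=\pi[x]$, where $\pi$ is a linear map on $\mathbb G\otimes\mathbb R$ such that*
$$\delta^{-1}|\xi|_{\mathcal W}\le\|\pi\xi\|\le D|\xi|_{\mathcal W}.$$

*Proof.* Take linearly independent $w_1,\dots,w_s\in\mathcal W$. Their minor on $J$ is a non-zero integer, so $H\cap\mathbb G^J$ is finite. The dimensions of $H$ and $\mathbb G^J$ sum to $n$, and hence $H\mathbb G^J=\mathbb G$. This gives $x'$.

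Let $\pi\xi$ be the unique vector supported on $J$ such that $w_l\cdot\pi\xi=w_l\cdot\xi$ for all $l$. Then $[x']=\pi[x]$, and $|\xi|_{\mathcal W}=|\pi\xi|_{\mathcal W}\le\delta\|\pi\xi\|$. By Cramer's rule, $\|\pi\xi\|\le s\cdot s!\,\delta^{s-1}|\xi|_{\mathcal W}\le D|\xi|_{\mathcal W}$. ∎

**Lemma 5.** *The space $I(Z)$ is spanned by its circuits. Let $f$ be a circuit, and let $E$ be full in $Z$, of diameter at most $R$ for $|\cdot|_f$. Then*
$$h(f^x)\le D^2(1+R),\qquad x\in E.$$
*Also, $|x/y|_f\le h(f^x)+h(f^y)$ for all $x,y\in\mathbb G$.*

*Proof.* The support of a non-zero element of $I(Z)$ contains that of a circuit, and subtracting a suitable multiple of the circuit shrinks it. This proves the first assertion. It also shows that any element of $I(Z)$ supported within the support of $f$ is a multiple of $f$.

Let $f$ have $t\le D$ terms. Form the matrix with entries $(y/x)^a$, where $y\in E$ indexes the rows and the exponents $a$ of $f$ index the columns. Since $I(E)=I(Z)$, its kernel is the line spanned by the coefficient vector of $f^x$. That vector is therefore proportional to the vector of signed maximal minors of $t-1$ independent rows. Each row has projective height at most $(t-1)R$, so
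$$h(f^x)\le(t-1)^2R+\log\{(t-1)!\}\le D^2(1+R).$$

Finally, if $c_a$ and $c_b$ are non-zero coefficients of $f$, then $h(c_ax^a/c_bx^b)\le h(f^x)$, and likewise for $y$. The quotient of these two numbers is $(x/y)^{a-b}$. ∎

**Lemma 6.** *Let $S$ be a subspace of dimension at most $r$ in a real seminormed space, and let $0<\rho\le R$. A ball of radius $R$ in $S$ is covered by at most $(1+2R/\rho)^r$ balls of radius $\rho$. A set of diameter at most $R$, all of whose points are within $\rho/4$ of $S$, is a union of at most $(13R/\rho)^r$ sets of diameter at most $\rho$.*

*Proof.* For the first assertion, pass to the quotient by the null space of the seminorm, take a maximal $\rho$-separated subset of the ball, and compare volumes. For the second, replace each point by a point of $S$ within $\rho/4$ of it. These points lie in a ball of radius $3R/2$ in $S$, which is covered by at most $(1+12R/\rho)^r$ balls of radius $\rho/4$. ∎

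For the last lemma, let Assumption 1 hold over any $K$, and fix finitely many equations defining $V$. Call a subset of $V$ *good* if it lies in a coset contained in $V$.

**Lemma 7.** *(i) If every finite subset of a set $Z\subset V$ is a union of at most $N$ good sets, then so is $Z$.*

*(ii) Let $Z\subset V$ be finite. There are a $\overline{\mathbb Q}$-algebra $R\subset K$ and a homomorphism $\phi:R\to\overline{\mathbb Q}$ with the following properties. The algebra $R$ contains the coefficients of the equations, and the coordinates of the points of $Z$ together with their inverses. A set $E\subset Z$ is good for $V$ if and only if $\phi(E)$ is good for the variety $V^\phi$ defined by the specialized equations.*

*Proof.* By linear independence of characters, $xH\subset V$ holds exactly when, in each equation, the terms with any given restriction to $H$ sum to zero at $x$. We may therefore enlarge $H$ to the identity component of the group defined by all relations $z^a=z^b$ that hold on $H$ between monomials of degree at most $\delta$. These subtori form a finite list $\mathcal H$, depending only on $n$ and $\delta$.

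Hence $E$ is good if and only if, for some $H\in\mathcal H$, all the following quantities vanish:

- the sums just described, at all $x\in E$;
- the numbers $(x/y)^w-1$, for $x,y\in E$ and $w$ in a fixed basis of the characters trivial on $H$.

For each $H$, a failure is witnessed by at most two points. Since $\mathcal H$ is finite, a set is good whenever all its finite subsets are. Part (i) now follows from compactness of the space of colourings of $Z$ with $N$ colours.

For (ii), let $R$ be generated by the stated elements and by the inverses of all non-zero quantities in the above list, for $x,y\in Z$ and $H\in\mathcal H$. The Nullstellensatz provides a $\overline{\mathbb Q}$-algebra homomorphism $\phi:R\to\overline{\mathbb Q}$. It preserves both the vanishing and the non-vanishing of each of these quantities. ∎

## References

[1] Amoroso, F. and Viada, E. (2009). Small points on subvarieties of a torus. *Duke Math. J.* **150** 407–442.

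[2] Bombieri, E. and Gubler, W. (2006). *Heights in Diophantine Geometry*. Cambridge: Cambridge Univ. Press.

[3] Bombieri, E. and Zannier, U. (1995). Algebraic points on subvarieties of $\mathbb G_m^n$. *Internat. Math. Res. Notices* **1995** 333–347.

[4] Dill, G.A. (2020). Generalized Vojta–Rémond inequality. *Int. J. Number Theory* **16** 107–120. Cited as in arXiv:1811.07784.

[5] Evertse, J.-H. (2002). Points on subvarieties of tori. In *A Panorama of Number Theory or the View from Baker's Garden* 214–230. Cambridge: Cambridge Univ. Press.

[6] Evertse, J.-H., Schlickewei, H.P. and Schmidt, W.M. (2002). Linear equations in variables which lie in a multiplicative group. *Ann. of Math.* **155** 807–836.

[7] Faltings, G. (1991). Diophantine approximation on abelian varieties. *Ann. of Math.* **133** 549–576.

[8] Gao, Z., Ge, T. and Kühne, L. (2021). The uniform Mordell–Lang conjecture. arXiv:2105.15085.

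[9] Han, Z., Luo, W. and Yu, J. (2026). Uniform Mordell–Lang conjecture for semiabelian varieties. arXiv:2609.17233.

[10] Laurent, M. (1984). Équations diophantiennes exponentielles. *Invent. Math.* **78** 299–327.

[11] Martínez, C. (2019). The number of maximal torsion cosets in subvarieties of tori. *J. Reine Angew. Math.* **755** 103–126.

[12] Mumford, D. (1965). A remark on Mordell's conjecture. *Amer. J. Math.* **87** 1007–1016.

[13] Poonen, B. (1999). Mordell–Lang plus Bogomolov. *Invent. Math.* **137** 413–425.

[14] Rémond, G. (2000). Décompte dans une conjecture de Lang. *Invent. Math.* **142** 513–545.

[15] Rémond, G. (2002). Sur les sous-variétés des tores. *Compositio Math.* **134** 337–366.

[16] Rémond, G. (2005). Inégalité de Vojta généralisée. *Bull. Soc. Math. France* **133** 459–495.

[17] Sturmfels, B. and Tevelev, J. (2008). Elimination theory for tropical varieties. *Math. Res. Lett.* **15** 543–562.

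[18] Vojta, P. (1996). Integral points on subvarieties of semiabelian varieties, I. *Invent. Math.* **126** 133–181.
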